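\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\bS{\mathbb S}
\def\bP{\mathbb P}
\def\bE{\mathbb E}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cL{\mathscr L}
\def\se{\mathsf e}
\def\sS{\mathsf S}
\def\ip#1#2{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{From time symmetry to Fourier's law: the nonlinear heat equation for a chain of rotors with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
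\maketitle

\begin{abstract}
We study a chain of coupled rotors whose Hamiltonian dynamics is perturbed by random collisions that conserve energy and act on the momenta only. We prove that under diffusive scaling the energy profile converges to the solution of the nonlinear heat equation with the Green--Kubo conductivity. This holds for every smooth periodic potential, every positive collision rate, and all initial laws with entropy of the order of the system size. The dynamics is neither gradient nor reversible, and it satisfies no sector condition. We rely instead on its symmetry under the joint reversal of time and momenta. The symmetry bounds the dissipation of conditioned processes, much as Mielke, Peletier and Renger extract a dissipation potential from a time-symmetric rate function. It also leads to a Liouville theorem: at each temperature, the stationary perturbations of equilibrium form a one-dimensional space.
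\end{abstract}

\section{Introduction}

Fourier's law states that heat flows down the temperature gradient, with a conductivity that depends only on the local temperature. Deriving it for a Hamiltonian lattice is a well-known unsolved problem \cite{BLR00}. A standard way to approach the problem is to add a noise that conserves energy. The noise supplies the ergodicity that cannot be proved for the deterministic system, and on the Euler time scale this suffices to obtain macroscopic equations \cite{OVY93,FFL94}.

Heat is conducted on the longer, diffusive time scale, where much less is known. Harmonic chains with noise can be treated because their energy current has an explicit decomposition into a gradient and a fluctuating part. Anharmonic chains have no such formula. The general method for non-gradient systems \cite{Var93} then asks that the Hamiltonian vector field be dominated by the noise. This is the sector condition, and it fails when the noise leaves the positions alone. The following question has therefore remained open:
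\begin{itemize}
\item[] \emph{Does the energy of an anharmonic chain, perturbed by a conservative noise on the momenta alone, evolve according to a heat equation?}
\end{itemize}
We show that it does for a chain of rotors with random collisions.

\subsection{The rotor chain with collisions}

Let $\bS=\R/2\pi\Z$, and let $V:\bS\to\R$ be smooth with $\min V=0$. The usual example is $V(r)=1-\cos r$. A configuration is $\eta=(r_x,p_x)_{x\in\Z/N\Z}$, where $p_x\in\R$ is a momentum and $r_x\in\bS$ stands for the angle difference $q_{x+1}-q_x$. The energy at site $x$ is $e_x=p_x^2/2+V(r_x)$, and the Hamiltonian vector field is
\[
A=\sum_xA_x,\qquad A_x=p_x\partial_{q_x}+F_x\partial_{p_x},\qquad
\partial_{q_x}=\partial_{r_{x-1}}-\partial_{r_x},\qquad F_x=V'(r_x)-V'(r_{x-1}).
\]
In addition, each pair $(p_x,p_{x+1})$ is rotated by a uniform random angle at rate $\gamma>0$. Write $P_{xy}$ for the average over rotations of $(p_x,p_y)$, and put $Q_{xy}=1-P_{xy}$, $P_x=P_{x,x+1}$ and $Q_x=Q_{x,x+1}$. The generator is
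\[
\cG=A-\gamma\sum_xQ_x .
\]
Energy is locally conserved:
\begin{equation}\label{eq:cons}
\cG e_x=j_{x-1}-j_x+\frac\gamma4\big(p_{x+1}^2+p_{x-1}^2-2p_x^2\big),\qquad j_x=-p_{x+1}V'(r_x).
\end{equation}
For every temperature $\theta>0$, the product measure $\mu_\theta$ with one-site density proportional to $\exp(-e_x/\theta)$ is invariant. In $L^2(\mu_\theta)$ each $A_x$ is antisymmetric and each $Q_{xy}$ is an orthogonal projection. The mean energy $\se(\theta)=\mu_\theta[e_0]\ge\theta/2$ is an increasing bijection of $(0,\infty)$.

\subsection{The heat equation}

Let $\mathcal J=\sum_xj_x$. The Green--Kubo formula for the conductivity reads
\begin{equation}\label{eq:GK}
\kappa(\theta)=\frac\gamma4+\lim_{\lambda\downarrow0,\ N\to\infty}\frac1{N\theta^2}\int_0^\infty e^{-\lambda t}\,\mu_\theta\big[\mathcal J\,e^{t\cG}\mathcal J\big]\,dt .
\end{equation}
Our first main result, Theorem~\ref{th:first}, classifies the stationary perturbations of $\mu_\theta$. It shows in particular that this joint limit exists, and that $\gamma/4\le\kappa\le\gamma/4+\|V''\|_\infty/\gamma$.

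Now let $\eta_t$ be the process with generator $N^2\cG$, and consider the empirical energy
\[
\pi^N_t=\frac1N\sum_xe_x(\eta_t)\,\delta_{x/N}\qquad\text{on }\T=\R/\Z .
\]
Our second main result, Theorem~\ref{th:second}, states that $\pi^N_t$ converges in probability to $\se(\theta(t,u))\,du$, where $\theta$ is the unique weak solution of
\begin{equation}\label{eq:heat}
\partial_t\,\se(\theta)=\partial_u\big(\kappa(\theta)\,\partial_u\theta\big).
\end{equation}
We assume only that $\pi_0^N$ converges and that the initial relative entropy is $O(N)$. There is no small parameter, and the initial state need not be a local equilibrium.

\subsection{From time symmetry to Fourier's law}

Mielke, Peletier and Renger \cite{MPR14} showed that the rate function $\cL$ of a process with detailed balance splits as
\begin{equation}\label{eq:MPR}
\cL(z,s)=\Psi(z,s)+\Psi^*\big(z,-D\cS(z)\big)+\ip{D\cS(z)}{s}.
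\end{equation}
Here $\cS$ is one half of the relative entropy, and $\Psi,\Psi^*\ge0$ are even in their second argument. So the part of $\cL$ that changes sign under time reversal is an entropy difference, and the remaining part is dissipation. The identity holds along all paths, typical or not.

Our chain does not satisfy detailed balance. However, reversing time has the same effect on it as reversing all momenta. We use this symmetry twice.

First, adding \eqref{eq:MPR} to its time reverse bounds $\Psi^*$ along any path of finite cost. The same argument bounds the dissipation of our process after conditioning on an unlikely event (Proposition~\ref{prop:diss}). This is our only a priori estimate. It lets us condition on one macroscopic path and then pass to the limit at each point $(t,u)$ separately.

Second, the limit at $(t,u)$ is a stationary first-order perturbation of equilibrium, and we split it into parts that are even and odd under time reversal. On a box of length $L$ the odd part has norm $O(L^{1/2})$, because the dissipation controls it directly. If the perturbation has no mean temperature gradient, the even part has norm $o(L^{3/2})$. The Hamiltonian field only couples one part to the other. We show that its contribution to the dissipation balance is at most $C/L$ times the product of the two norms, which is $o(L)$. Hence the dissipation per site vanishes. This argument replaces the sector condition.

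\subsection{Relation with earlier work}

Heat conduction by random exchanges of energy goes back to \cite{KMP82}. For harmonic chains with conservative noise see \cite{BO05,Sim13,KOS18}, and see \cite{CLO23} for a version in which a chaotic dynamics replaces the noise.

For anharmonic chains, the closest result is that of Olla and Sasada \cite{OS13}. They prove that the energy \emph{fluctuations in equilibrium} follow the linearized heat equation, for a noise that also acts on the positions and gives a sector condition. For noise on the momenta alone, Bernardin and Olla \cite{BO11} prove convergence of the Green--Kubo formula in the case of velocity flips. The papers \cite{LO12,BHLLO15} treat weak coupling. We know of no earlier derivation of the nonlinear heat equation for an anharmonic chain with energy-conserving noise on the momenta.

Several ingredients of the proof are borrowed. Proposition~\ref{prop:diss} is a form of the Donsker--Varadhan bound \cite{DV75}. The proof of local equilibrium follows \cite{GPV88,FFL94}. Theorem~\ref{th:first} plays the role of Varadhan's characterization of closed forms \cite{Var93,BS21}, and the use of a Caccioppoli inequality in particle systems is inspired by \cite{GGM22,FGW24}. The test functions in Lemma~\ref{lem:even} are a microcanonical version of those used in hypocoercivity \cite{DMS15}. The commutator estimate in Proposition~\ref{prop:liouville} is related to those of \cite{DL89,AT14}. What we add is a smoothing whose strength grows exponentially in space, combined with the splitting by parity.

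\section{Stationary perturbations of equilibrium}\label{sec:forms}

In this section $\theta$ is fixed and $\mu=\mu_\theta$ is the product measure on $(\bS\times\R)^\Z$. Norms and inner products are those of $L^2(\mu)$. We write $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xh=h\circ\tau_x$. The words \emph{even} and \emph{odd}, and the notation $h=h^e+h^o$, refer to the reversal of all momenta. Let $\cF_L=\sigma(r_x,p_x:|x|\le L)$. We use three classes of local functions:
\begin{itemize}
\item $\cC$ consists of the smooth bounded functions with bounded gradient;
\item $\cK$ consists of the continuous functions that grow at most linearly in $p$;
\item $\cP_L$ consists of the $\cF_L$-measurable polynomials in $p$ with smooth coefficients in $r$.
\end{itemize}
If $h$ changes sign under a reflection of the plane $(p_x,p_{x+1})$, then $Q_xh=h$. This applies when $h$ is odd in one of the two momenta, or antisymmetric in them.

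\subsection{Stationary forms}

Suppose that $(1+\epsilon G)\mu$ is stationary to first order in $\epsilon$. Then $\Gamma(h)=\ip Gh$ vanishes on the range of $\cG$. In infinite volume $G$ is only a formal sum, but the functions $\omega_x=Q_xG$ make sense.

\begin{definition}\label{def:form}
Let $\omega\in L^2(\mu)$ satisfy $Q_0\omega=\omega$, and put $\omega_x=\tau_x\omega$. We call $\omega$ a \emph{stationary form} if
\begin{equation}\label{eq:Gamma}
\Gamma\Big(Av+\sum_xQ_xK_x\Big):=\sum_x\ip{\omega_x}{\gamma v+K_x}
\end{equation}
is well defined, that is, if the right-hand side vanishes whenever the argument of $\Gamma$ does. Here $v\in\cC$, $K_x\in\cK$, and only finitely many $K_x$ are non-zero.
\end{definition}

The sum is finite, since $\ip{\omega_x}v=\ip{\omega_x}{Q_xv}$. We fix a stationary form $\omega$, and let constants depend on $V$, $\gamma$, $\theta$ and $\|\omega\|$. Our aim is to recover the potential $G$ on a box. The odd part is easy.

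\begin{lemma}\label{lem:odd}
For every $L\ge1$ there is an odd $W\in L^2(\cF_L)$ such that $\|W\|\le C\sqrt L$,
\[
Q_xW=\mu[\omega^o_x\,|\,\cF_L]\quad(-L\le x<L),\qquad
\ip W{Av}=\gamma\sum_x\ip{\omega_x}v\quad(v\in\cP_{L-1}\text{ even}).
\]
\end{lemma}

\begin{proof}
Let $h\in\cK$ be odd and $\cF_L$-measurable. It has an orthogonal decomposition $h=\sum_{|x|\le L}h_x$, where $h_x\in\cK$ is odd in $p_x$ and even in each $p_y$ with $y<x$. Since $h_x=Q_xh_x$,
\[
|\Gamma(h)|=\Big|\sum_x\ip{\omega_x}{h_x}\Big|\le\sqrt{2L+1}\,\|\omega\|\,\|h\|.
\]
Let $W$ represent this functional. The first identity follows from $\Gamma(Q_xh)=\ip{\omega_x}h$. The second holds by \eqref{eq:Gamma} for even $\cF_{L-1}$-measurable $v\in\cC$, and extends to $\cP_{L-1}$ by truncating the momenta.
\end{proof}

\subsection{Dependence on the momenta}

Let $B$ be an interval of $n\ge2$ sites, and let $\Pi_B$ be the average over all rotations of $p_B=(p_x)_{x\in B}$. We use the spectral gap of Kac's walk \cite{Jan01,CCL03}, in the form
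\begin{equation}\label{eq:kac}
\|h-\Pi_Bh\|^2\le\frac Cn\sum_{x<y\text{ in }B}\|Q_{xy}h\|^2 .
\end{equation}
Let $\varsigma_x$ exchange $p_x$ and $p_{x+1}$. The map $\Sigma=\varsigma_{y-2}\circ\dots\circ\varsigma_x$ carries the value $p_x$ to the site $y-1$, and so
\begin{equation}\label{eq:carry}
Q_{xy}h=(Q_{y-1}h)\circ\Sigma-Q_{xy}(h\circ\Sigma-h).
\end{equation}
As $\|h\circ\varsigma_z-h\|\le2\|Q_zh\|$, this gives
\begin{equation}\label{eq:move}
\|Q_{xy}h\|\le2\sum_{x\le z<y}\|Q_zh\|.
\end{equation}
Let $\cP^B$ be the span of the products of a polynomial in $p_B$ with a function in $\cK$ that depends on $p_B$ only through $|p_B|$, and vanishes for $|p_B|$ outside a compact subset of $(0,\infty)$.

\begin{lemma}\label{lem:mom}
There is $G_B\in L^2(\mu)$ such that $\Gamma(h)=\ip{G_B}h$ for all $h\in\cP^B$ with $\Pi_Bh=0$. Moreover, there is a linear functional $c$ on the space of stationary forms such that $c(\omega)=0$ implies $\|G_B\|=o(n^{3/2})$ as $n\to\infty$.
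\end{lemma}

\begin{proof}
Sums in this paragraph run over the bonds inside $B$. By \eqref{eq:kac} and \eqref{eq:move}, $D=\sum_xQ_x$ is invertible on $\ker\Pi_B$. Its inverse preserves $\cP^B\cap\ker\Pi_B$, because the polynomials of bounded degree on a sphere form a finite-dimensional invariant space. Put $G_B=D^{-1}\sum_x\omega_x$. For $h\in\cP^B\cap\ker\Pi_B$ we have $h=\sum_xQ_xD^{-1}h$, and hence $\Gamma(h)=\ip{G_B}h$. Taking $h=Q_xK$ with $K$ in the dense class $\cP^B$ shows that $Q_xG_B=\omega_x$ for all bonds inside $B$.

Let $\delta=\omega\circ\varsigma_0-\omega$ and $\mathsf T=\tau_1\circ\varsigma_0$. When $p_0$ is carried $m$ steps to the right inside $B$, the function $G_B$ changes by $\sum_{i=0}^{m-1}\delta\circ\mathsf T^i$. Let $\eta^\flat$ be obtained from $\eta$ by deleting $p_0$ and moving $p_1,p_2,\dots$ one site to the left. In the coordinates $(p_0,\eta^\flat)$ the measure $\mu$ is a product, and $\mathsf T$ fixes $p_0$ and shifts $\eta^\flat$. By the mean ergodic theorem,
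\[
\frac1m\sum_{i=0}^{m-1}\delta\circ\mathsf T^{i}\to\bar\delta(p_0)\qquad\text{and}\qquad
\frac1m\sum_{i=1}^{m}\delta\circ\mathsf T^{-i}\to\bar\delta(p_0)\qquad\text{in }L^2(\mu),
\]
for one function $\bar\delta$ that depends linearly on $\omega$. Thus \eqref{eq:carry} gives
\begin{equation}\label{eq:long}
Q_{x,x+m}G_B=-m\,Q_{x,x+m}\bar\delta(p_x)+o(m)\qquad\text{in }L^2(\mu),
\end{equation}
uniformly in $B$ and $x$. We may also carry $p_{x+m}$ to the left. Since $\delta\circ\varsigma_0=-\delta$, this gives $Q_{x,x+m}G_B=m\,Q_{x,x+m}\bar\delta(p_{x+m})+o(m)$.

Comparing the two formulas, we find that $\bar\delta(p)+\bar\delta(p')$ is rotation invariant. Rotations preserve the degree in the Hermite expansion, and $H_k(p)+H_k(p')$ is rotation invariant only for $k=0,2$. Hence $\bar\delta(p)=c(\omega)p^2+\text{const}$. If $c(\omega)=0$, then \eqref{eq:long} and \eqref{eq:kac} give $\|G_B\|^2=o(n^3)$.
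\end{proof}

\subsection{Dependence on the angles}

The noise says nothing about functions of $r$. We control them through $A$, with the momenta of a larger box serving as a heat reservoir. Let $\cB=\{-L+1,\dots,L-2\}$ index the bonds inside $[-L+1,L-1]$.

\begin{lemma}\label{lem:even}
Assume that $c(\omega)=0$. For large $L$ there are an even $G\in L^2(\cF_L)$ and an even function $0\le\chi\le1$, invariant under rotations of $(p_x)_{|x|\le L}$, such that
\begin{enumerate}[(i)]
\item $\|G\|=o(L^{3/2})$ and $\mu(\chi\ne1)\to0$ as $L\to\infty$;
\item $Q_xG=\mu[\chi\omega_x^e\,|\,\cF_L]$ for $-L\le x<L$;
\item $\big|\ip G{Av}-\gamma\sum_{x\in\cB}\ip{\chi\omega_x}v\big|\le C\|v\|$ for all odd $v\in\cP_{L-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Energy shells.} Let $I=[-L-2,L+2]$, $B=[-aL,aL]$ and $n=2aL+1$, where $a$ is the large integer of Lemma~\ref{lem:poincare}. Put
\[
U=\sum_{x=-L-3}^{L+2}V(r_x),\qquad k=\tfrac12|p_B|^2,\qquad E=k+U,\qquad\vartheta=\frac{2k}n,\qquad\beta=\frac{n/2-1}k .
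\]
The choice of $a$ ensures that $U\le n\theta/8$. Let $\chi=\chi_0(E/n\theta)$, where $0\le\chi_0\le1$ is smooth, supported in $(\frac14,1)$, and equal to $1$ on $[\frac13,\frac34]$. Then $\mu(\chi\ne1)\to0$ by the law of large numbers. On the support of $\chi$, both $\vartheta$ and $\beta$ are bounded above and below.

We regard functions of $r_{-L-3},\dots,r_{L+2}$ as functions of the angles $q_y$, $|y|\le L+3$. The energy $E$ and the outer angles $q_\pm=q_{\pm(L+3)}$ are treated as parameters. We write $\partial_y$, $\nabla$ and $\Delta$ for derivatives in $q_I$ at fixed parameters, and $\partial$ for the derivative in any one of the three parameters. Given $E$ and $\sigma=q_+-q_-$, the inner angles have the law
\begin{equation}\label{eq:nu}
\nu(dq_I)\propto(E-U)^{n/2-1}\,dq_I ,
\end{equation}
and given the angles as well, $p_B$ is uniform on a sphere. The operator $\Delta_\nu=\Delta-\beta\nabla U\cdot\nabla$ is symmetric in $L^2(\nu)$. For $y\in I$ the field $A_y$ conserves $E$ and $\sigma$. Therefore
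\begin{equation}\label{eq:AE}
AE=\sum_{z\in B\setminus I}p_zF'_z,\qquad\text{with bounded functions $F'_z$ of $r$.}
\end{equation}

For $h\in\cP_L$ let $\bar h=\Pi_Bh$ and $\hat h=\mu[h|E,\sigma]=\nu[\bar h]$. We claim that $\chi(h-\hat h)$ lies in the domain of $\Gamma$, and that
\begin{equation}\label{eq:claim}
\big|\Gamma\big(\chi(h-\hat h)\big)\big|\le C\big(\|G_B\|+L\big)\|h\|.
\end{equation}
Lemma~\ref{lem:mom} gives this bound for $\chi(h-\bar h)$. It remains to treat $h_1=\chi(\bar h-\hat h)$.

\emph{Regularity in the parameters.} Let $m=2L+1$ and $k'=\frac12\sum_{|x|\le L}p_x^2$. Given $k$, the momenta in $[-L,L]$ have a density proportional to $k^{1-n/2}(k-k')_+^{(n-m)/2-1}$. The $k$-derivative of its logarithm has bounded second moment on the support of $\chi$. Indeed, there $k$ is of order $n$, and $(k-k')/k$ has a $\mathrm{Beta}(\frac{n-m}2,\frac m2)$ law with $m\le n/2$. So $|\partial_k\bar h|^2\le C\,\Pi_B(h^2)$.

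The function $\bar h$ depends on the parameters only through $k=E-U$, and $|\partial k|\le C$. Also $|\partial\log(E-U)^{n/2-1}|\le C$, which controls the derivative of $\nu$. It follows that
\[
\|h_1\|+\|\partial h_1\|\le C\|h\|.
\]

\emph{The Poisson equation.} On each shell let $w$ be the mean-zero solution of $\Delta_\nu w=h_1$. It is a smooth function of $(r,E)$. In $L^2(\nu)$, the Poincar\'e inequality of Lemma~\ref{lem:poincare} gives $\|\nabla w\|\le C\|h_1\|$. The Hessian of $-\log(E-U)^{n/2-1}$ is at least $\beta\nabla^2U\ge-C$. Hence Bochner's formula bounds the Hilbert--Schmidt norm of the Hessian of $w$:
\[
\|\nabla^2w\|^2\le\|h_1\|^2+C\|\nabla w\|^2 .
\]
Finally, $\Delta_\nu\partial w=\partial h_1+\partial(\beta\nabla U)\cdot\nabla w$ with $|\partial(\beta\nabla U)|\le C$. Therefore $\|\nabla\partial w\|\le C(\|\partial h_1\|+\|\nabla w\|)$. We integrate these bounds over the shells. For the vector field $g=\nabla w/\vartheta$ we obtain
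\begin{equation}\label{eq:g}
\|g\|+\|\nabla g\|+\|\partial g\|\le C\|h\|.
\end{equation}

\emph{The test function.} Let $\tilde v=\sum_{y\in I}p_yg_y\in\cC$. We have $F_y=-\partial_yU$ for $y\in I$, and $\nabla\vartheta=-\frac2n\nabla U$. Thus $\vartheta\sum_y\partial_yg_y-\nabla U\cdot g=\Delta_\nu w$, and $A\tilde v=h_1+h_2+h_3$ with
\[
h_2=\sum_{y,z\in I}(p_yp_z-\vartheta\delta_{yz})\,\partial_zg_y,\qquad
h_3=\sum_{y\in I}p_y\Big(\sum_\pm p_{\pm(L+3)}\,\partial_{q_\pm}g_y+\partial_Eg_y\,AE\Big).
\]
We estimate $\Gamma$ on $A\tilde v$, $h_2$ and $h_3$ using \eqref{eq:g}.
\begin{itemize}
\item For bonds inside $B$ we have $Q_x\tilde v=p_xg_x+p_{x+1}g_{x+1}$, where $g_y=0$ for $y\notin I$. The two bonds that leave $B$ contribute at most $C\|\tilde v\|$. So $|\Gamma(A\tilde v)|\le C\sqrt L\,\|h\|$.
\item We have $h_2\in\cP^B$ and $\Pi_Bh_2=0$. On the sphere, the variance of a quadratic form is at most $2\vartheta^2$ times its squared Hilbert--Schmidt norm. So $|\Gamma(h_2)|\le C\|G_B\|\,\|h\|$.
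\item By \eqref{eq:AE}, the term $y$ of $h_3$ is odd in $p_y$, and its norm is at most $C\sqrt n\sum_\partial\|\partial g_y\|$. So $|\Gamma(h_3)|\le C\sqrt{nL}\,\|h\|$.
\end{itemize}
This proves \eqref{eq:claim}.

\emph{Conclusion.} Let $G$ be the even part of the element of $L^2(\cF_L)$ that represents the functional $h\mapsto\Gamma(\chi(h-\hat h))$. Then (i) follows from \eqref{eq:claim} and Lemma~\ref{lem:mom}. For (ii), note that $\widehat{Q_xh}=0$ and $\chi Q_xh=Q_x(\chi h)$.

For (iii), the function $Av=\sum_{y\in I}A_yv$ is even, lies in $\cP_L$, and satisfies $\widehat{Av}=0$. Hence
\[
\ip G{Av}=\Gamma\big(A(\chi v)\big)-\Gamma(vA\chi).
\]
The first term equals $\gamma\sum_x\ip{\omega_x}{\chi v}$, and only four bonds outside $\cB$ contribute to it. By \eqref{eq:AE}, $vA\chi$ is a sum of at most $n$ terms. Each is odd in one momentum and has norm at most $C\|v\|/n$. This gives (iii).
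\end{proof}

\subsection{The dissipation balance}

Formally, we would now test the equation for $G$ with $W$ and the equation for $W$ with $G$. On adding the two, the Hamiltonian terms cancel and the dissipation remains. Neither function is an admissible test function, so we smooth them first.

\begin{proposition}\label{prop:liouville}
If $c(\omega)=0$, then $\omega=0$.
\end{proposition}

\begin{proof}
On $L^2(\cF_{L-1})$ define, with adjoints taken with respect to $\mu$,
\[
\cM=\sum_{|x|<L}e^{|x|}\big(\partial_{p_x}^*\partial_{p_x}+\partial_{r_x}^*\partial_{r_x}\big),\qquad
R_t=(1+t\cM)^{-1},\qquad
\sS=\frac4L\int_{e^{-L/2}}^{e^{-L/4}}R_t\,\frac{dt}t .
\]
We extend $R_t$ and $\sS$ to $L^2(\mu)$ by first conditioning on $\cF_{L-1}$. Then $0\le\sS\le1$, and $\sS$ preserves parity and $\cP_{L-1}$. Write $\cE$ for the quadratic form of $\cM$. By the spectral theorem,
\begin{equation}\label{eq:square}
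\int_0^\infty\cE(R_th)\,dt\le\|h\|^2\qquad\text{and}\qquad t\,\cE(R_th)\le\|h\|^2 .
\end{equation}
The second bound shows that $\sS$ nearly removes the dependence on the outermost sites:
\begin{equation}\label{eq:edge}
\|\partial_{p_x}\sS h\|+\|\partial_{r_x}\sS h\|\le Ce^{-L/4}\|h\|\qquad\text{for }|x|=L-1 .
\end{equation}

The summands of $\cM$ are non-negative and commute, and $\|p_xh\|\le C(\|h\|+\|\partial_{p_x}h\|)$. So $\|Av\|\le C_L(\|v\|+\|\cM v\|)$, and $A\sS$ is bounded. By density we may take $v=\sS G$ in Lemma~\ref{lem:odd} and $v=\sS W$ in Lemma~\ref{lem:even}(iii). In the first of these, the two bonds that leave $[-L+1,L-1]$ are negligible, by \eqref{eq:edge} and the Gaussian Poincar\'e inequality. Adding the two relations gives
\begin{equation}\label{eq:balance}
\ip G{A\sS W}+\ip W{A\sS G}=\gamma\sum_{x\in\cB}\big(\ip{\chi\omega_x}{\sS W}+\ip{\omega_x}{\sS G}\big)+O(\sqrt L).
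\end{equation}

\emph{The left-hand side.} On $\cP_{L-1}$ we have $A=A^\circ+p_L\partial_{r_{L-1}}-V'(r_{-L})\partial_{p_{-L+1}}$, where $A^\circ$ is antisymmetric on $L^2(\cF_{L-1})$. The last two terms are negligible by \eqref{eq:edge}. What remains is $\ip{G'}{[A^\circ,\sS]W'}$, where primes denote conditioning on $\cF_{L-1}$.

With the obvious omissions at the ends of the box,
\[
[\partial_{p_x},A^\circ]=\partial_{r_{x-1}}-\partial_{r_x},\qquad
[\partial_{r_x},A^\circ]=V''(r_x)(\partial_{p_x}-\partial_{p_{x+1}}).
\]
Neighbouring weights in $\cM$ are comparable and $A^\circ$ is antisymmetric. Therefore, for $g,h\in\cP_{L-1}$,
\[
|\ip g{[\cM,A^\circ]h}|=|\cE(g,A^\circ h)+\cE(A^\circ g,h)|\le C\,\cE(g)^{1/2}\cE(h)^{1/2}.
\]
Now $[A^\circ,R_t]=tR_t[\cM,A^\circ]R_t$. By \eqref{eq:square} and the Cauchy--Schwarz inequality, $[A^\circ,\sS]$ has operator norm at most $C/L$. Hence the left-hand side of \eqref{eq:balance} is at most
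\[
\frac CL\|G\|\,\|W\|+o(1)=o(L).
\]

\emph{The right-hand side.} Let $x\in\cB$ and $\mathcal N_x=\partial_{p_x}^*\partial_{p_x}+\partial_{p_{x+1}}^*\partial_{p_{x+1}}$. The projection $Q_x$ commutes with $\mathcal N_x$, and with all terms of $\cM$ other than those in $p_x$ and $p_{x+1}$. So
\[
|\ip g{[\cM,Q_x]h}|\le Ce^{|x|}\|\mathcal N_x^{1/2}g\|\,\|\mathcal N_x^{1/2}h\|.
\]
Since $\sum_{x\in\cB}e^{|x|}\mathcal N_x\le C\cM$, the resolvent identity and \eqref{eq:square} give, for any functions $g_x$ and $h$,
\[
\sum_{x\in\cB}|\ip{g_x}{[Q_x,\sS]h}|\le\frac CL\Big(\sum_{x\in\cB}\|g_x\|^2\Big)^{1/2}\|h\|.
\]
We apply this with $(g_x,h)=(\omega_x,G)$ and with $(g_x,h)=(\chi\omega_x,W)$. In both cases $Q_xg_x=g_x$, and the bound is $o(L)$. So in \eqref{eq:balance} we may replace $\sS G$ by $\sS Q_xG=\sS(\chi\omega_x^e)$, and $\sS W$ by $\sS Q_xW=\sS\omega_x^o$.

The $\omega_x$ are identically distributed and $\mu(\chi\ne1)\to0$, so $\sup_x\|(1-\chi)\omega_x\|\to0$. We arrive at
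\[
\sum_{x\in\cB}\ip{\omega_x}{\sS\omega_x}=o(L).
\]
Every term of this sum is non-negative. For a fixed local polynomial $h$, $|x|\le L/8$ and $t\le e^{-L/4}$, we have $\|(1-R_t)\tau_xh\|^2\le t\,\cE(\tau_xh)\le C_he^{-L/8}$. By approximation, $\ip{\omega_x}{\sS\omega_x}\to\|\omega\|^2$ uniformly for $|x|\le L/8$. Hence $\omega=0$.
\end{proof}

\subsection{The first main result}

\begin{theorem}\label{th:first}
For every $\theta>0$ the following hold.
\begin{enumerate}[(i)]
\item The joint limit \eqref{eq:GK} exists. The function $\kappa$ is measurable, and $\gamma/4\le\kappa(\theta)\le\gamma/4+\|V''\|_\infty/\gamma$.
\item The stationary forms are the multiples of a single form $\omega^\theta$. It satisfies $\|\omega^\theta\|\ge\theta/2$,
\[
\ip{\omega^\theta}{\cos p_1-\cos p_0}=\theta^2\frac d{d\theta}e^{-\theta/2},\qquad
\ip{\omega^\theta}{j_0}=-\theta^2\Big(\kappa(\theta)-\frac\gamma4\Big).
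\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:liouville} the linear functional $c$ is injective. So the space of stationary forms has dimension at most one. We construct a non-zero element.

On the ring of $N$ sites let $g=(\lambda-\cG^*)^{-1}\mathcal J$. This function is translation invariant and has mean zero. As $j_0=Q_0j_0$, the expression under the limit in \eqref{eq:GK} equals $\theta^{-2}\ip{Q_0g}{j_0}$. The operator $A$ generates a unitary group and the $Q_x$ are bounded. Therefore
\[
\frac\lambda N\|g\|^2+\gamma\|Q_0g\|^2=\ip{Q_0g}{j_0}.
\]
It follows that $0\le\ip{Q_0g}{j_0}\le\|j_0\|^2/\gamma$, where $\|j_0\|^2=\theta\mu[V'^2]=\theta^2\mu[V'']$.

Identify the ring with an interval centred at the origin. Let $b$ be a weak limit of $Q_0g$ along any sequence with $\lambda\to0$ and $N\to\infty$, and put $b_x=\tau_xb$. For $v\in\cC$, translation invariance gives
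\[
\lambda|\ip gv|=\frac\lambda N\Big|\Big\langle g,\sum_x\tau_x\big(v-\mu[v]\big)\Big\rangle\Big|\le C\sqrt\lambda .
\]
Suppose now that $Av+\sum_xQ_xK_x=0$, so that $\cG v=-\sum_xQ_x(\gamma v+K_x)$. Passing to the limit in $\ip g{\cG v}=\ip{\lambda g-\mathcal J}v$, we obtain
\begin{equation}\label{eq:b}
\sum_x\ip{b_x}{\gamma v+K_x}=\sum_x\ip{j_x}v .
\end{equation}

The form $\zeta=(p_1^2-p_0^2)/4$ satisfies the same relation. Indeed, let $X=\sum_{|y|\le R}ye_y$ with $R$ large. Then $Q_xX=\zeta_x$ on the relevant bonds, and
\[
\sum_x\ip{\zeta_x}{K_x}=-\ip X{Av}=\ip{AX}v=\sum_x\ip{j_x}v ,
\]
while $\sum_x\ip{\zeta_x}v=0$ by telescoping. Therefore $\omega^\theta=\zeta-b$ is a stationary form.

By the translation invariance of $g$, the function $b$ is orthogonal to $\zeta$ and to $\cos p_1-\cos p_0$. So $\ip{\omega^\theta}\zeta=\|\zeta\|^2=\theta^2/4$. This gives $\|\omega^\theta\|\ge\theta/2$. It also fixes the multiple, so that $b$ does not depend on the sequence. Hence the limit \eqref{eq:GK} exists, and $\kappa=\gamma/4+\theta^{-2}\ip b{j_0}$. As a pointwise limit of measurable functions, $\kappa$ is measurable.

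Finally, $\ip\zeta{j_0}=0$, and $\ip\zeta{\cos p_1-\cos p_0}$ is the covariance of $p_0^2/2$ and $\cos p_0$. This covariance equals $\theta^2\frac d{d\theta}\mu_\theta[\cos p_0]$, and $\mu_\theta[\cos p_0]=e^{-\theta/2}$.
\end{proof}

\section{The hydrodynamic limit}

Let $\mu^N$ be the measure $\mu_1$ on the ring. One may equally take $\mu_1$ conditioned on $\sum_xr_x=0$, which is the case of periodic angles $q_x$. In this section $\|\cdot\|$ is the norm of $L^2(\mu^N)$, for which \eqref{eq:move} still holds. Let $\bP_N$ be the law on $[0,T]$ of the process with generator $N^2\cG$ and initial law $f^N\mu^N$. We assume that
\begin{equation}\label{eq:init}
\sup_N\frac1N\int f^N\log f^N\,d\mu^N<\infty\qquad\text{and}\qquad\pi_0^N\to\pi_0\quad\text{weakly in probability},
\end{equation}
where $\pi_0$ is a deterministic finite measure on $\T$.

For large $C_0$, the event $\{f^N\le e^{C_0N},\ \sum_xe_x\le C_0N\}$ has probability close to one, uniformly in large $N$. The limit that we identify does not depend on $C_0$. After conditioning the initial law, we may and do assume that both bounds hold almost surely. The energy bound then holds at all times.

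We call $\bP'_N=\bP_N(\,\cdot\,|\,\Omega_N)$ a \emph{conditioning} if $\Omega_N$ are events in path space with $\bP_N(\Omega_N)\ge N^{-1/2}$, possibly only along a subsequence. We write $f_t$ for the density of $\eta_t$ under $\bP_N'$ with respect to $\mu^N$, and
\[
[K]_N=\int_0^T\frac1N\sum_x\bE'_N\,K\big(t,x/N,\tau_x\eta_t\big)\,dt .
\]
Constants in this section do not depend on the events $\Omega_N$.

\subsection{Dissipation from time symmetry}

A conditioned process need not be Markov, and its law does not solve the Kolmogorov equation. Time symmetry bounds its dissipation all the same.

\begin{proposition}\label{prop:diss}
For every conditioning, $D_t:=N\sum_x\|Q_x\sqrt{f_t}\|^2$ satisfies $\int_0^TD_t\,dt\le C$.
\end{proposition}

\begin{proof}
Let $\bP^{\rm eq}$ be the law of the process started from $\mu^N$. Then $d\bP'_N/d\bP^{\rm eq}\le\sqrt Ne^{C_0N}$. Take $\xi_t=\frac12\log(f_t+\epsilon)$, which is a bounded version of the covector $D\cS$ in \eqref{eq:MPR}. Let $Y$ be the sum of $\xi_t(\eta_t)-\xi_t(\eta_{t-})$ over all collisions, and let
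\[
H=\gamma N^2\int_0^T\sum_x\big(e^{-\xi_t}P_xe^{\xi_t}-1\big)(\eta_t)\,dt .
\]
Under $\bP^{\rm eq}$ the variable $e^{Y-H}$ has mean one. The reversed process has $-A$ in place of $A$, and the same collisions. Time reversal changes the sign of $Y$ and leaves $H$ unchanged, so $e^{-Y-H}$ also has mean one. Averaging the two gives $\bE^{\rm eq}e^{-H}\le1$. By the entropy inequality, $-\bE_N'H\le CN$. As $\epsilon\to0$, the left-hand side tends to $\gamma N\int_0^TD_t\,dt$.
\end{proof}

We shall use the following consequence of the Cauchy--Schwarz inequality, valid for every density $f$:
\begin{equation}\label{eq:CS}
\Big|\int f\,Q_{xy}K\,d\mu^N\Big|\le2\|Q_{xy}\sqrt f\|\Big(\int f\,(K^2+P_{xy}K^2)\,d\mu^N\Big)^{1/2}.
\end{equation}
Moreover, \eqref{eq:move} gives
\begin{equation}\label{eq:far}
\frac1N\sum_x\|Q_{x,x+z}\sqrt{f_t}\|^2\le\frac{4z^2}{N^2}D_t\qquad(1\le z<N).
\end{equation}

\begin{lemma}\label{lem:apriori}
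For every conditioning the following hold.
\begin{enumerate}[(i)]
\item $[\mathbf 1\{p_0^2>M\}]_N\le C/M^2$ for all $M\ge1$.
\item $N[\phi\,\cG v]_N\to0$ for all $v\in\cC$ and $\phi\in C_c^1((0,T)\times\T)$.
\item For $\phi\in C^\infty(\T)$ and $s<t$, with discrete derivatives $\nabla^N$ and $\Delta^N$,
\begin{equation}\label{eq:energy}
\bE'_N\big[\pi^N_t(\phi)-\pi^N_s(\phi)\big]=N\big[\mathbf 1_{[s,t]}\nabla^N\phi\;j_0\big]_N+\frac\gamma4\big[\mathbf 1_{[s,t]}\Delta^N\phi\;p_0^2\big]_N+o(1).
\end{equation}
\item For such $\phi$ there is $C_\phi$ such that, for all fixed $s<t$ and all large $N$,
\[
\bP_N\big(|\pi^N_t(\phi)-\pi^N_s(\phi)|>C_\phi\sqrt{t-s}\big)\le2N^{-1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\alpha_t(M)=\frac1N\sum_x\bP'_N(p_x(t)^2>M)$. If $p_x^2+p_y^2>M$, then after a uniform rotation both squares exceed $M/10$ with probability at least $1/2$. Splitting $\sqrt{f_t}$ into $P_{xy}\sqrt{f_t}$ and $Q_{xy}\sqrt{f_t}$, we get
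\[
\bP'_N(p_x^2>M)\le4\,\bP'_N\big(p_x^2>M/10,\ p_y^2>M/10\big)+5\|Q_{xy}\sqrt{f_t}\|^2 .
\]
At most $20C_0N/M$ sites have $p_y^2>M/10$. We average over $x$ and over $1\le y-x\le\lceil\Lambda N/M\rceil$, with $\Lambda$ a large constant. For $4\Lambda\le M\le2C_0N$, \eqref{eq:far} gives
\[
\alpha_t(M)\le10^{-3}\alpha_t(M/10)+CD_t/M^2 .
\]
For larger $M$ we have $\alpha_t(M)=0$. Hence $\sup_MM^2\alpha_t(M)\le C(1+D_t)$, and we integrate in time.

(ii) and (iii). Apply Dynkin's formula to $N^{-2}\sum_x\phi(t,x/N)\tau_xv$, and to $\pi^N_t(\phi)$ using \eqref{eq:cons}. Under $\bP_N$ the two martingales have variance at most $C/N$ and $C[p_0^4]_N/N$ respectively, with brackets taken for the trivial conditioning. By (i) and the energy bound, $[p_0^4]_N\le C\log N$. Since $\bP'_N\le\sqrt N\,\bP_N$, both martingales tend to zero in $L^2(\bP'_N)$.

(iv) We have $j_0=Q_0j_0$ and $j_0^2\le Cp_1^2$. By \eqref{eq:CS}, Proposition~\ref{prop:diss} and the energy bound, the right-hand side of \eqref{eq:energy} is at most $\frac12C_\phi\sqrt{t-s}+o(1)$ in absolute value, for every conditioning. Suppose that $\{\pi^N_t(\phi)-\pi^N_s(\phi)>C_\phi\sqrt{t-s}\}$ had probability at least $N^{-1/2}$ for infinitely many $N$. Conditioning on it would contradict this bound. The same argument applies to $-\phi$.
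\end{proof}

\subsection{Local equilibrium and the local force}

In this subsection we fix a conditioning that concentrates on one path. That is, we assume that $\pi^N_t\to\pi_t$ in $\bP'_N$-probability for every $t$, where $(\pi_t)$ is deterministic and weakly continuous. We pass to subsequences freely. A \emph{test function} is a continuous function $K(t,u,\eta)$ that is local in $\eta$.

\begin{lemma}\label{lem:LE}
There is $\theta(t,u)\in(0,\infty)$ such that $\pi_t=\se(\theta(t,u))\,du$ for almost every $t$. For every test function of at most quadratic growth in $p$,
\[
[K]_N\to m[K],\qquad\text{where }m=dt\,du\,\mu_{\theta(t,u)}(d\eta).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}(i), $[K]_N$ converges along a subsequence, for all such $K$, to the integral against a measure $m=dt\,du\,m_{t,u}$. The $m_{t,u}$ are translation invariant, and $\pi_t$ has the density $e(t,u)=m_{t,u}[e_0]$ for almost every $t$.

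\emph{One block.} By \eqref{eq:CS}, $m_{t,u}$ is invariant under every $P_x$, and hence under all rotations of finitely many momenta. By Freedman's theorem \cite{Fre62}, there is a random $\Theta$ such that, given $r$ and $\Theta$, the $p_x$ are independent centred Gaussians of variance $\Theta$. It is the limit of $\Theta_\ell=(2\ell+1)^{-1}\sum_{|y|\le\ell}p_y^2$. The entropy inequality gives $[\log^+(1/|p_0|)]_N\le C$, so $\Theta>0$ almost surely.

Lemma~\ref{lem:apriori}(ii) now gives $m_{t,u}[Av]=0$ for $v\in\cC$. Take $v=p_xg(r)h(\Theta_\ell)$, with $g$ smooth and local and $h\in C_c^\infty(0,\infty)$. Only the terms that are even in every momentum survive, and as $\ell\to\infty$ we get
\[
m_{t,u}\big[h(\Theta)\,(\Theta\,\partial_{q_x}g+F_xg)\big]=0\qquad\text{for all }x .
\]
Condition on $\Theta$, on the $r_x$ outside an interval, and on the sum of those inside. The last identity says that the inner angles then form the chain \eqref{eq:chain} with $\beta=1/\Theta$. The same holds under $\mu_\Theta$, and the influence of the end points vanishes as the interval grows. Hence $m_{t,u}$ is a mixture of the measures $\mu_\Theta$.

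\emph{Two blocks.} Let $c_z^\ell$ and $e_z^\ell$ be the averages of $\cos p_x$ and $e_x$ over $z<x\le z+\ell$. Let $\ell<z<N/2$ and $i\ne i'$ in $[1,\ell]$. The product $(\cos p_i-\cos p_{z+i})(\cos p_{i'}-\cos p_{z+i'})$ is antisymmetric in $p_i$ and $p_{z+i}$. So \eqref{eq:CS} and \eqref{eq:far} give
\[
[(c_0^\ell-c_z^\ell)^2]_N\le C\big(\ell^{-1}+z/N\big).
\]
Under $m$, the pair $(c_0^\ell,e_0^\ell)$ converges in $L^1$ to $(e^{-\Theta/2},\se(\Theta))$. Given $\delta>0$, there is therefore a bounded Lipschitz function $h$ with $m[|e_0^\ell-h(c_0^\ell)|]<\delta$ for all large $\ell$. For large $N$ and $\ell<z\le\epsilon N$ it follows that
\[
[|e_0^\ell-e_z^\ell|]_N\le2\delta+C_\delta(\ell^{-1}+\epsilon)^{1/2}.
\]
Average over $z$ with a smooth weight. The average of $e^\ell_z$ converges to a mollification of the deterministic function $e(t,\cdot)$. Letting $N\to\infty$, $\ell\to\infty$, $\epsilon\to0$ and $\delta\to0$, in this order, we obtain $\se(\Theta)=e(t,u)$ almost surely under $m$.
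\end{proof}

\begin{lemma}\label{lem:force}
There is $\omega\in L^2(m)$ such that $N[Q_xK]_N\to m[\omega_xK]$ for all $x$ and all test functions of at most linear growth in $p$. For almost every $(t,u)$, the function $\omega(t,u,\cdot)$ is a stationary form at temperature $\theta(t,u)$.
\end{lemma}

\begin{proof}
By \eqref{eq:CS}, Proposition~\ref{prop:diss} and Lemma~\ref{lem:LE},
\begin{equation}\label{eq:L2}
\limsup_NN\big|[Q_0K]_N\big|\le C\,m[K^2]^{1/2}.
\end{equation}
A diagonal argument and the Riesz representation theorem give $\omega$. It satisfies $Q_0\omega=\omega$, because $Q_0P_0=0$. A shift of the summation index gives the statement for general $x$.

Suppose that $Av+\sum_xQ_xK_x=0$. Then $\cG v=-\sum_xQ_x(\gamma v+K_x)$, and Lemma~\ref{lem:apriori}(ii) gives $\sum_xm[\phi\,\omega_x(\gamma v+K_x)]=0$ for all $\phi$. So the condition in Definition~\ref{def:form} holds for this relation at almost every $(t,u)$. The set of such relations on a fixed interval is separable for the supremum norm with weight $(1+|p|^2)^{-1}$. This norm dominates the norm of each $L^2(\mu_\theta)$. One null set therefore serves for all relations.
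\end{proof}

\subsection{The second main result}

Let $\Phi(\theta)=\int_0^\theta\kappa$. A \emph{weak solution} of \eqref{eq:heat} with initial datum $\pi_0$ is a weakly continuous path of finite measures with the following two properties. First, $\pi_t=\se(\theta(t,u))\,du$ for almost every $t$, with $\theta>0$ and $\theta\in L^2((0,T)\times\T)$. Second,
\begin{equation}\label{eq:weak}
\pi_t(\phi)-\pi_0(\phi)=\int_0^t\!\!\int_\T\phi''\,\Phi(\theta)\,du\,ds\qquad\text{for all }t\in[0,T],\ \phi\in C^\infty(\T).
\end{equation}

\begin{theorem}\label{th:second}
Let $V$ be smooth and periodic, let $\gamma>0$, and assume \eqref{eq:init}. Then \eqref{eq:heat}, with the conductivity \eqref{eq:GK}, has a unique weak solution $(\pi_t)$ with initial datum $\pi_0$. For every $t\in[0,T]$, $\pi^N_t$ converges weakly to $\pi_t$ in probability.
\end{theorem}

\begin{proof}
\emph{Uniqueness.} For two solutions, put $w=\se(\theta)-\se(\theta')$ and $Z_t=\int_0^t(\Phi(\theta)-\Phi(\theta'))\,ds$. Then $w$ and $\partial_tZ$ are in $L^2$, and $w=\partial_u^2Z$. Hence
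\[
\int_0^T\!\!\int_\T w\,\partial_tZ=-\frac12\int_\T|\partial_uZ_T|^2\le0 .
\]
Both $\se$ and $\Phi$ are strictly increasing, so $\theta=\theta'$.

\emph{Conditioning on one path.} Let $\Omega^0_N$ be events whose probabilities are bounded below along a subsequence. Let $\mathcal D\subset[0,T]$ be a countable dense set containing $0$. The family $(\pi^N_t)_{t\in\mathcal D}$ takes values in a compact metrizable space. Choose a limit of its laws given $\Omega_N^0$, and a point $(\pi_t)_{t\in\mathcal D}$ in the support of that limit.

Intersect $\Omega_N^0$ with neighbourhoods of this point that shrink sufficiently slowly. This gives events $\Omega_N$ with $\bP_N(\Omega_N)\ge N^{-1/4}$. By Lemma~\ref{lem:apriori}(iv), $(\pi_t)$ extends to a weakly continuous path, and $\pi^N_t\to\pi_t$ in $\bP_N'$-probability for every $t$. By \eqref{eq:init}, the path starts at the given datum.

\emph{Fourier's law.} Lemma~\ref{lem:force} and Theorem~\ref{th:first} give
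\[
\omega(t,u,\cdot)=\varrho(t,u)\,\omega^{\theta(t,u)},\qquad\text{with }\varrho\,\theta\in L^2((0,T)\times\T).
\]
Let $K=\cos p_1-\cos p_0$, so that $Q_0K=K$. Summation by parts and Lemma~\ref{lem:LE} give $N[\phi K]_N\to-\iint\partial_u\phi\,e^{-\theta/2}$. By Lemma~\ref{lem:force} the same quantity tends to $m[\phi\,\omega K]$. Thus
\[
\partial_ue^{-\theta/2}=-\tfrac12\varrho\,\theta^2e^{-\theta/2}\qquad\text{in the sense of distributions.}
\]
For almost every $t$, the function $e^{-\theta/2}$ is therefore in $H^1(\T)$, and $\partial_u\log\theta=\varrho\,\theta$ on the open set $\{0<\theta<\infty\}$. So $\log\theta$ is bounded on each component of that set, which must then be all of $\T$. In particular $\partial_u\theta=\varrho\,\theta^2$.

Since $\int_\T\theta\le2C_0$, we have
\[
\sup_\T\theta\le C+C\Big(\sup_\T\theta\Big)^{1/2}\|\varrho\,\theta\|_{L^2(\T)} .
\]
Hence $\sup_\T\theta$ is integrable in time, and $\theta\in L^2((0,T)\times\T)$. By Theorem~\ref{th:first}, the Hamiltonian current is
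\[
\mu_\theta[\omega j_0]=-\big(\kappa(\theta)-\tfrac\gamma4\big)\,\partial_u\theta=-\partial_u\big(\Phi(\theta)-\tfrac\gamma4\theta\big).
\]
We pass to the limit in \eqref{eq:energy}, using \eqref{eq:L2} to approximate the indicator function. The result is \eqref{eq:weak}.

\emph{Convergence.} Taking $\Omega^0_N$ to be the whole path space shows that a weak solution $\bar\pi$ exists. Suppose that, for some $t$, $\phi$ and $\delta>0$, the event $\{|\pi^N_t(\phi)-\bar\pi_t(\phi)|\ge\delta\}$ had probability bounded below along a subsequence. Taking it as $\Omega_N^0$, with $t\in\mathcal D$, would produce a second weak solution. This contradicts uniqueness.
\end{proof}

\section{Conclusion and discussion}

We asked whether an anharmonic chain with conservative noise on the momenta conducts heat according to Fourier's law. For rotors with collisions the answer is yes, and the proof has three steps.

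\textit{Step 1: Dissipation along conditioned paths.} Time symmetry bounds the dissipation of every conditioned process of moderate cost. This gives local equilibrium along a deterministic profile, and a square-integrable stationary form at almost every macroscopic point.

\textit{Step 2: Classification.} A stationary form without a temperature gradient has a small even potential and a much smaller odd one. The Hamiltonian field cannot then sustain a positive dissipation per site, so the form vanishes.

\textit{Step 3: Identification.} The only remaining form is the one produced by linear response. The local current is therefore the Green--Kubo conductivity times minus the temperature gradient.

\bigskip

\textit{The gradient structure of the limit.} Let $s(e)$ be the thermodynamic entropy, so that $s'(\se(\theta))=1/\theta$. Formally, \eqref{eq:heat} is the flow of the gradient system with
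\[
\cS(e)=-\frac12\int_\T s(e)\,du,\qquad\Psi^*(e,\xi)=\int_\T\kappa(\theta)\,\theta^2\,|\partial_u\xi|^2\,du ,
\]
in the normalization of \cite{MPR14}. So the limit has a symmetric dissipation potential although the chain has no detailed balance. We do not prove a large-deviation principle with the corresponding rate function \eqref{eq:MPR}. Concentration of energy is likely to affect it, as it does for the KMP process in higher dimensions \cite{Hey26}.

\textit{What is not covered.} We use the boundedness of the forces in two places. It makes the Hamiltonian current linear in the momenta, so that the second moment of the current is uniformly integrable. It also lets the reservoir in Lemma~\ref{lem:even} dominate the potential energy. Chains with unbounded forces need another argument. We also use that the collisions exchange energy between sites, in Lemmas~\ref{lem:mom} and~\ref{lem:apriori}. The case of velocity flips alone remains open.

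\appendix

\section{A Poincar\'e inequality on the energy shells}

Consider angles $q_1,\dots,q_\ell$, with $q_0$ and $q_{\ell+1}$ prescribed, and with density proportional to
\begin{equation}\label{eq:chain}
\prod_{i=0}^\ell e^{-\beta V(q_{i+1}-q_i)} .
\end{equation}
Read in either direction, they form a Markov chain whose transition densities are at least $e^{-2\beta\max V}$ times the uniform density. So the influence of each end point decays exponentially with the distance. In particular, two such chains that differ in one end point can be coupled so that the expected number of disagreements is at most $C_1=e^{2\beta\max V}$. The measure \eqref{eq:nu} is a mean-field perturbation of such a chain, and we treat it by path coupling \cite{BD97}.

\begin{lemma}\label{lem:poincare}
There are an integer $a\ge3$ and a constant $C$, depending only on $V$ and $\theta$, such that the following holds for large $L$ and $n=2aL+1$. We have $U\le n\theta/8$, and for all $E\in[n\theta/4,n\theta]$ and all $q_\pm$, the measure \eqref{eq:nu} satisfies
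\[
\Var_\nu(w)\le C\,\nu\big[|\nabla w|^2\big]\qquad\text{for all smooth }w .
\]
\end{lemma}

\begin{proof}
The bound on $U$ holds for large $a$. Then $E-U\in[n\theta/8,n\theta]$, so $\beta$ stays in a compact range independent of $a$. Let $C_1$ be the largest value of the above constant over this range.

A \emph{block} is the intersection of $I$ with an interval of $\ell$ sites, where blocks are counted with multiplicity. Each site belongs to $\ell$ blocks and is adjacent to at most two. Consider the dynamics that resamples each block from $\nu$ at rate one. Start two copies from configurations that differ only at the site $x$.
\begin{itemize}
\item Updating a block that contains $x$ removes the disagreement.
\item For a block adjacent to $x$, both conditional laws are within $C\ell^2/n$ in total variation of chains \eqref{eq:chain} with a common $\beta$. The update creates at most $C_1+C\ell^3/n$ disagreements on average.
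\item For any other block, the two conditional laws differ only through a bounded change of $E-U$. The difference of their log-densities has oscillation at most $C\ell/n$. The update creates at most $C\ell^2/n$ disagreements on average.
\end{itemize}
There are at most $2L+5+\ell$ blocks. The Hamming distance therefore has drift at most
\[
-\ell+2C_1+C\ell^3/n+C\ell^2(2L+5+\ell)/n .
\]
This is at most $-1$ if we choose $\ell\ge2C_1+2$, then $a$ large, and then $L$ large.

By path coupling, the oscillation of any bounded function decays at least like $e^{-t}$ under the semigroup. The dynamics is reversible, so its spectral gap is at least one. Thus $\Var_\nu(w)$ is at most the sum over blocks of the mean conditional variances. Each conditional law has a density on a torus of dimension at most $\ell$ that is bounded above and below by constants. It therefore satisfies a Poincar\'e inequality with a uniform constant, and the lemma follows.
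\end{proof}

\end{document}
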